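\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Entropy classifies ergodic toral automorphisms,\\ both finitarily and at the Borel level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two ergodic toral automorphisms of the same entropy are shown to be Borel isomorphic away from their periodic points, by a map which is a homeomorphism between sets of full Haar measure. No hyperbolicity is assumed. We prove that every ergodic toral automorphism is finitarily Bernoulli, answering a question of Lind, and that it contains every free Borel system of smaller entropy. The latter property does not follow from weak specification: it fails for an ergodic automorphism of a totally disconnected compact group.
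\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}

A matrix $A\in GL_d(\Z)$ acts ergodically on $\T^d=\R^d/\Z^d$ precisely when none of its eigenvalues is a root of unity. Katznelson \cite{Katz} proved that $A$ is then isomorphic to a Bernoulli shift. By Ornstein's theorem, entropy therefore classifies these maps up to measurable isomorphisms that are defined almost everywhere.

When $A$ is hyperbolic, this classification has been sharpened in two directions. By the work of Keane and Smorodinsky \cite{KS1,KS2}, the isomorphism can be made \emph{finitary}, meaning that it and its inverse are continuous after a null set is removed. By Hochman's Borel generator theorem \cite{Hoch}, it can be defined at \emph{every} non-periodic point, so that it matches all non-atomic ergodic measures at once, and also the orbits that no invariant probability measure sees. Both results reach the torus through Markov partitions and shifts of finite type (SFTs).

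From dimension four on, an ergodic automorphism may have eigenvalues of modulus one, and this route is closed. Such a map is not expansive and has no Markov partition. Its fine smooth partitions are never weak Bernoulli, and if it is irreducible then it has no nonzero homoclinic point and contains no topological copy of a non-trivial mixing SFT \cite{LindQ,LS}. Our main result is that both refinements nevertheless hold.

\begin{thm}\label{thm:main}
Let each of $Y_1,Y_2$ be an ergodic toral automorphism or a non-trivial mixing SFT, and suppose that they have the same topological entropy. Then there is a Borel isomorphism between their sets of non-periodic points which restricts to a homeomorphism between invariant sets of full measure for the measures of maximal entropy.
\end{thm}

In particular, two such systems are Borel isomorphic if and only if they have the same entropy and the same number of periodic orbits of each length. The theorem has two halves.

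\begin{thm}\label{thm:finitary}
Every ergodic toral automorphism, with Haar measure, is finitarily isomorphic to a Bernoulli shift.
\end{thm}

This was asked by Lind in the early 1980s. He verified a necessary condition, that return times to open sets have exponential tails \cite{LindQ,LindR}. To our knowledge no non-hyperbolic case of Theorem \ref{thm:finitary} was known.

\begin{thm}\label{thm:embedding}
Let $A$ be an ergodic toral automorphism of entropy $h$. Every free Borel system whose ergodic invariant probability measures all have entropy less than $h$ admits an equivariant Borel injection into $(\T^d,A)$.
\end{thm}

For a single ergodic measure, and modulo a null set, this is a theorem of Quas and Soo \cite{QS}, which answered a question of Lind and Thouvenot. Burguet \cite{Bur} and Chandgotia and Meyerovitch \cite{CM} obtained embeddings modulo a set that is null for all invariant probability measures. These works rest on the specification property established by Marcus \cite{Mar}. The problem of embedding the remaining set is discussed in Boyle's survey \cite{Boyle}, and is studied for certain $\Z^d$-subshifts in \cite{CU}.

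\subsection{Remark about the role of specification}

One might expect Theorem \ref{thm:embedding} to follow from specification as well. It does not. Let $S$ denote the shift, and consider the compact group
\[
Y_\infty=\{(y_j)_{j\ge0}\,:\,y_j\in\F_2^{\Z},\ y_j=Sy_{j+1}+y_{j+1}\},
\]
on which $S$ acts in every coordinate. This is the horizontal shift in Ledrappier's example \cite{Led}. Being an inverse limit of full $2$-shifts, it is a mixing group automorphism of entropy $\log2$. For the same reason it has weak specification: any orbit segments can be $\varepsilon$-shadowed by a single orbit, with gaps depending only on $\varepsilon$.

\begin{prop}\label{prop:example}
There is a Borel system without invariant probability measures that does not embed in $Y_\infty$. Consequently the non-periodic parts of $Y_\infty$ and of the full $2$-shift are not Borel isomorphic.
\end{prop}

\subsection{Structure of the proof}

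Suppose that $A$ is irreducible. An orbit in $\T^d$ lifts to a sequence $z_{n+1}=A(z_n+v_n)$ in $\R^d$, with digits $v_n\in\Z^d$. Bounded digits determine bounded stable and unstable components. On the central subspace, however, $A$ is an isometry, so errors there never decay and the initial condition is never forgotten. These are the two difficulties to overcome.

Section \ref{sec:splitting} deals with the first. We cancel central errors exactly, using finitely many digits, by a hierarchy of ever finer corrections. This reduces both theorems to irreducible matrices, and it lets us write data into orbits in Section \ref{sec:embedding}. The reduction is a version of Lind's splitting theorem for skew products \cite{LindS}, which he made finitary for hyperbolic fibers \cite{LindF}. A problem of the same kind, for real-valued cocycles, underlies Slutsky's theorem on regular cross sections of Borel flows \cite{Slu}.

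Section \ref{sec:finitary} deals with the second. We cut unstable plaques into full returns, as in a Young tower \cite{Young}, and choose the stopping times so that the number of returns of each length does not depend on the central coordinate. (Boyle, Buzzi and G\'omez \cite{BBG} equalize loop counts in a related way for Markov shifts.) This gives a finitary renewal factor of full entropy. We are still free to label the returns in a manner that depends on the central coordinate. We do so in such a way that a random sequence of labels folds the whole central disc down to one point, and then the factor map has a finitary inverse.

\subsection{Further remarks}

Continuity at all non-periodic points cannot be required in Theorem \ref{thm:main}, since these points form a connected set in the torus and a totally disconnected set in an SFT. It fails even for two SFTs, by a theorem of Salo \cite{Salo}. We do not estimate coding lengths, and we do not treat solenoids, nilmanifolds or algebraic $\Z^d$-actions.

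\section{Notation and conventions}

A \emph{Borel system} $(X,T)$ is an automorphism of a standard Borel space. Its set of non-periodic points is $\Free(X)$, and it is \emph{free} if $X=\Free(X)$. An \emph{embedding} is an equivariant Borel injection. We write $h(X)$ for the supremum of the entropies of the invariant probability measures. Adapting a term of Boyle, we call $X$ \emph{dark} if it has no such measure; then $X$ is free and we set $h(X)=0$. A set $D\subseteq X$ has \emph{bounded gaps} if $X$ is covered by finitely many translates of $D$.

If $X$ is a separable metric space, $T$ is a homeomorphism and $\mu$ is an invariant probability measure, a map on $X$ is \emph{finitary} if its restriction to some conull set is continuous. A set is finitary if its indicator is, and an isomorphism is finitary if both it and its inverse are. We quote the following results.

\begin{itemize}
\item[(H)] If $\Sigma$ is a non-trivial mixing SFT, then every free Borel system whose ergodic measures all have entropy less than $h(\Sigma)$ embeds in $\Sigma$. Also, every free Borel system has an equivariant Borel map to a free system of arbitrarily small entropy \cite[Theorem 1.1, Sections 3.3 and 9]{Hoch}.
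\item[(KS)] Mixing finite-state Markov chains of equal entropy are finitarily isomorphic \cite{KS1,KS2}. Via Markov partitions, this gives Theorem \ref{thm:finitary} for hyperbolic automorphisms.
\item[(R)] A mixing countable-state Markov chain of finite entropy, whose return times to a state have exponential tails, is finitarily isomorphic to a Bernoulli shift \cite{Rud}.
\item[(B)] Haar measure is the unique measure of maximal entropy of an ergodic toral automorphism \cite{Berg}.
\item[(St)] Vectors of norm at most $1$ in $\R^m$ with sum zero can be ordered so that all partial sums have norm at most $m$ (the Steinitz lemma, \cite{GS}).
\end{itemize}

In Sections \ref{sec:prelim}--\ref{sec:finitary} the matrix $A$ is ergodic and \emph{irreducible}, that is, its characteristic polynomial is irreducible over $\mathbb{Q}$. Let $\R^d=E^s\oplus E^c\oplus E^u$ be its decomposition into stable, central and unstable subspaces. Put $E^{cs}=E^c\oplus E^s$ and $m=\dim E^c$, and write $v^s,v^c,v^u,v^{cs}$ for the components of $v$. By Kronecker's theorem and $|\det A|=1$, both $E^s$ and $E^u$ are nonzero. By irreducibility, $v\mapsto v^s$ and $v\mapsto v^u$ are injective on $\Z^d$.

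Since $A$ is diagonalizable over $\mathbb{C}$, there are Euclidean norms on the three subspaces, and $\lambda<1$, such that $A|_{E^c}$ is an isometry while $A|_{E^s}$ and $A^{-1}|_{E^u}$ have norm at most $\lambda$. On $\R^d$ we use the maximum of the three norms. Closed balls about $0$ in these subspaces are denoted $B^c(r)$, $B^{cs}(r)$, and so on. The entropy of $A$ is $\log\Lambda$, where $\Lambda=|\det A|_{E^u}|$.

For a Borel system $(X,T)$ and $z:X\to\R^d$ let
\[
\partial z=A^{-1}z\circ T-z .
\]
Thus $\partial z=v$ means $z(Tx)=A(z(x)+v(x))$. If $v$ is bounded, the uniformly convergent series
\begin{equation}\label{eq:green}
Gv=\sum_{n\ge1}A^nv^s\circ T^{-n}-\sum_{n\ge0}A^{-n}v^u\circ T^n
\end{equation}
satisfies $\partial Gv=v^s+v^u$.

\section{Preliminary constructions}\label{sec:prelim}

\begin{lem}\label{lem:lattice}
There is $\kappa>0$ such that $\Z^d+B^{cs}(\varepsilon)+B^u(\varepsilon^{-\kappa})=\R^d$ for all $0<\varepsilon\le1/2$. In particular $\Z^d$ projects densely to $E^{cs}$.
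\end{lem}

\begin{proof}
The ring $\Z[A]$ is a lattice in $\R[A]$. The elements of $\R[A]$ whose eigenvalues on $E^{cs}$ have modulus less than $1$ form a symmetric convex set, which has infinite volume because $E^u\ne0$. By Minkowski's theorem it contains some $0\neq P\in\Z[A]$, and $\det P\ne0$ because $\mathbb{Q}[A]$ is a field. Hence $\Z^d+P^k[0,1]^d=\R^d$ for all $k$. The set $P^k[0,1]^d$ shrinks exponentially in the direction $E^{cs}$ and grows at most exponentially in the direction $E^u$. Take $k$ proportional to $\log(1/\varepsilon)$.
\end{proof}

We also need the usual marker lemma, with attention to continuity.

\begin{lem}\label{lem:markers}
Let $X$ be free, let $D\subseteq X$ be a Borel set with bounded gaps, and let $N\ge1$. There is a Borel set $D^+\subseteq D$ with bounded gaps whose consecutive points are between $N$ and $2N$ steps apart under the induced map $T_D$. If $D$ is finitary for a measure $\mu$, then $D^+$ can be chosen finitary.
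\end{lem}

\begin{proof}
Cover $D$ by Borel sets $U_1,U_2,\ldots$, none of which contains two points of $D$ fewer than $N$ steps of $T_D$ apart. For $k=1,2,\ldots$ add to $D^+$ the points of $D\cap U_k$ that are at least $N$ steps from all points added earlier. The result is a maximal $N$-separated set. In the finitary case take the $U_k$ to be small balls with null boundaries. Whether a point of $U_k$ lies in $D^+$ is then decided by finitely many translates of the finitary sets $D,U_1,\ldots,U_k$.
\end{proof}

\section{A splitting theorem}\label{sec:splitting}

An \emph{$r$-alphabet} is a finite set $V\subseteq\Z^d$, with $0\in V=-V$, whose central projection $V^c$ has the following properties: it lies in $B^c(r)$; every point of $B^c(r)$ is at distance less than $r/4$ from it; and it generates a dense subgroup of $E^c$.

Any symmetric set $0\in U\subseteq\Z^d$ with $B^c(r)\subseteq\overline{U^c}$ contains an $r$-alphabet. Indeed, $\{v\in U:|v^c|\le r\}$ generates a subgroup of $\Z^d$ with dense central projection, and finitely many of its elements generate the same subgroup. In particular $r$-alphabets exist for every $r>0$.

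\begin{prop}\label{prop:control}
Let $V$ be an $r$-alphabet, $X$ a free Borel system, $D\subseteq X$ a Borel set with bounded gaps, and $e:X\to B^c(r/4)$ a Borel map vanishing off $D$. Then there are Borel maps $u:X\to V$, vanishing off $D$, and $w:X\to B^c((8m+16)r)$ such that
\[
\partial w=e+u^c .
\]
If $D$ and $e$ are finitary for a measure $\mu$, then $u$ and $w$ can be chosen finitary.
\end{prop}

This is trivial when $m=0$, so in the proof we assume $m\ge1$.

\subsection{Steering}

Fix a finite family $\mathcal V$ of $r$-alphabets and an integer $g$. A \emph{schedule} is a sequence $(t_j,V_j)_{j\ge0}$ with $t_j\in\Z$, $0<t_{j+1}-t_j\le g$ and $V_j\in\mathcal V$. A vector is \emph{reachable in $J$ steps} if it can be written as $\sum_{j<J}A^{-t_j}u_j$, with $u_j\in V_j$, so that the central component of every partial sum has norm at most $(2m+3)r$.

\begin{lem}\label{lem:steering}
There is $J=J(\mathcal V,g)$ such that, for every schedule, the vectors reachable in $J$ steps include an $r/2$-alphabet, and every point of $B^c(r)$ is at distance less than $r/8$ from the central component of one of them.
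\end{lem}

\begin{proof}
Both conclusions are preserved by powers of $A$, so we may assume $t_0=0$. The reachable sets are symmetric and increase with $J$. By K\"onig's lemma it is enough to find a $J$ for each schedule separately. For this it suffices to approximate each $c\in B^c(r)$ by central components of reachable vectors.

Along some subsequence, $V_j$ is a fixed alphabet $V$ and $A^{-t_j}|_{E^c}$ converges to a linear isometry $O$. The symmetric set $OV^c$ generates a dense subgroup, so $c$ is arbitrarily close to a sum $\sum_{i=1}^kOv_i^c$ of norm at most $2r$, with $v_i\in V$. Subtracting the mean from each term and applying (St), we order the terms so that all partial sums have norm at most $(2m+2)r$. Now use $v_1,\ldots,v_k$ at $k$ increasing and sufficiently late indices of the subsequence, and $0$ at all other indices.
\end{proof}

\subsection{Proof of Proposition \ref{prop:control}}

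Let $r_k=2^{-k}r$. We construct Borel sets $D_k$ with bounded gaps, Borel assignments $x\mapsto V_k(x)$ of $r_k$-alphabets to the points of $D_k$, each with finite range, and Borel maps $e_k:X\to B^c(r_k/4)$ vanishing off $D_k$. A \emph{$k$-control} is a Borel map $u$ that vanishes off $D_k$ and satisfies $u(x)\in V_k(x)$ on $D_k$. We begin with $(D_0,V_0,e_0)=(D,V,e)$.

\subsubsection*{The inductive step}

Let $J=J_k$ be given by Lemma \ref{lem:steering}, for the range of $V_k$ and twice the maximal gap of $D_k$. Let $D_{k+1}\subseteq D_k$ be given by Lemma \ref{lem:markers} with $N=4J$. It cuts the orbits into blocks. Consider the block starting at $x\in D_{k+1}$, and let $0=t_0<t_1<\cdots$ be the times at which it visits $D_k$. The \emph{block sum} of a function $f$ is $\sum_tA^{-t}f(T^tx)$, taken over this block. We define a $k$-control $u_k'$, zero unless specified, and divide the times $t_j$ among three tasks.

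\emph{Tracking.} At $t_0,t_2,t_4,\ldots$ choose $u_k'$ successively so that the partial block sum of $e_k+(u_k')^c$, up to and including that time, has norm less than $r_k/4$. This is possible because before the choice the norm is at most $3r_k/4$. All the partial sums then have norm less than $r_k/2$.

\emph{Steering.} After this, use the times $t_1,t_3,\ldots,t_{2J-1}$ to add a reachable vector which brings the norm of the whole block sum below $r_k/8$. Let $e_{k+1}(x)$ be the resulting block sum.

\emph{Reserving.} The points at times $t_{2J+1},t_{2J+3},\ldots,t_{4J-1}$ are called \emph{reserved}, and $x$ is their \emph{parent}. Let $V_{k+1}(x)$ be an $r_{k+1}$-alphabet of vectors reachable using these times. Fix a representation of each of its elements, with $0$ represented by zeros. These choices depend only on the pattern of $D_k$ and $V_k$ along the block, so $V_{k+1}$ has finite range. For a $(k+1)$-control $u$, let $\Theta_ku$ be the $k$-control that writes the representation of $u(x)$ on the reserved points of the block of $x$ and vanishes elsewhere.

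For every $(k+1)$-control $u$, the map $u_k'+\Theta_ku$ is a $k$-control, since the summands have disjoint supports. The function
\[
e_k+(u_k'+\Theta_ku)^c-e_{k+1}-u^c
\]
has zero block sums, and its partial block sums have norm at most $(4m+8)r_k$. It therefore equals $\partial w$, where $w$ vanishes on $D_{k+1}$ and $|w|\le(4m+8)r_k$.

\subsubsection*{Passing to the limit}

We want $k$-controls $u_k$ satisfying $u_k=u_k'+\Theta_ku_{k+1}$ for all $k$. Starting from $x\in D_k$, pass to the parent for as long as the current point is reserved at its level. If this stops at a point $y$ of level $l$, the equations force $u_l(y)=u'_l(y)$, and this value determines $u_k(x)$. If it never stops, put $u_k(x)=0$; this is consistent because $0$ is represented by zeros.

We obtain Borel maps $w_k$ with $|w_k|\le(4m+8)r_k$ and
\[
\partial w_k=(e_k+u_k^c)-(e_{k+1}+u_{k+1}^c).
\]
Since $e_k+u_k^c\to0$ uniformly, $u=u_0$ and $w=\sum_kw_k$ are as required.

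\subsubsection*{The finitary case}

Suppose that $D_k,V_k,e_k$ are finitary, and choose $D_{k+1}$ finitary. For each pattern along a block there are finitely many candidates for $u_k'$. Each of them works for a relatively open subset of the compact set of possible lists of values of $e_k$ on the block. Refine this open cover to a finite partition whose boundaries are null for the distribution of the list under $\mu$, and make $u_k'$ constant on each atom. Then $u_k'$, $e_{k+1}$ and $V_{k+1}$ are finitary.

Each point of $D_{k+1}$ is the parent of $J_k$ points, and $\mu(D_{k+1})\le\mu(D_k)/(4J_k)$. So the points of $D_k$ whose chain of parents reaches level $l$ have measure at most $4^{k-l}$, and almost every chain stops. Hence all $u_k$ and $w_k$ are finitary, and so is the uniform limit $w$. \qed

\begin{cor}\label{cor:split}
Let $X$ be a free Borel system and let $\psi:X\to\T^d$ be Borel. The skew product $(x,y)\mapsto(Tx,Ay+\psi(x))$ is Borel isomorphic to $T\times A$, by a map of the form $(x,y)\mapsto(x,y-\varphi(x))$. If $\psi$ is finitary, then $\varphi$ can be chosen finitary.
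\end{cor}

\begin{proof}
Lift $A^{-1}\psi$ to a bounded map $\xi:X\to\R^d$. In the finitary case use a translate of the unit cube whose boundary is hit with probability zero. Apply Proposition \ref{prop:control} with $D=X$, $e=\xi^c$ and $r$ large. Then $z=G(\xi+u)+w$ satisfies $\partial z=\xi+u$, so $\varphi=z\bmod\Z^d$ satisfies $\varphi\circ T=A\varphi+\psi$.
\end{proof}

\section{An embedding theorem for irreducible automorphisms}\label{sec:embedding}

\begin{prop}\label{prop:horseshoe}
There are mixing SFTs $\Sigma$, with entropy arbitrarily close to $\log\Lambda$, such that $\Free(\Sigma)$ embeds in $(\T^d,A)$.
\end{prop}

\begin{proof}
Choose $\varepsilon$ so that nonzero integer vectors have norm greater than $2\varepsilon(1+\|A\|)$. We use the following observation.
\begin{itemize}
\item[($*$)] Suppose that $z_{n+1}=A(z_n+v_n)$ with $v_n\in\Z^d$. If $\dist(z_n,\Z^d)\le2\varepsilon$ for $i\le n\le j$, and $|z_i|,|z_j|\le2\varepsilon$, then $\sum_{i\le n<j}A^{-n}v_n=0$.
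\end{itemize}
Indeed, the small representatives of the $z_n$ form an orbit of the linear map, so $z_j=A^{j-i}z_i$.

\emph{The digits.} Let $r=\varepsilon/(8m+16)$ and fix an $r$-alphabet $V$. Choose $b_*\in\Z^d$ with $|b_*^c|\le r/4$, and with $|b_*^s|$ so large that $|v^s|>\lambda|\tilde v^s|$ for all $v,\tilde v\in b_*+V$. Then $0\notin b_*+V$, and
\begin{equation}\label{eq:sync}
A^j(b_*+V)\cap(b_*+V)=\emptyset\qquad\text{for }j\ne0 .
\end{equation}
The symmetric convex body $B^s(1)+B^c(r/4)+A^LB^u(1)$ has volume proportional to $\Lambda^L$. By Blichfeldt's theorem and a greedy selection, for large $L$ it contains a set $\mathcal B\subseteq\Z^d$ with $|\mathcal B|\ge c\Lambda^L$ such that the sets $b+V$, $b\in\mathcal B$, are disjoint and omit $0$. Here $c>0$ does not depend on $L$.

By \eqref{eq:green} there is $M$, also independent of $L$, with the following property. If $v$ takes values in $\{0\}\cup(b_*+V)\cup(\mathcal B+V)$, and $v(T^nx)=0$ for $-M\le n\le L+M$, then $|Gv(x)|\le\varepsilon$.

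\emph{The map.} Let $\ell=L+2M+2$ and $N\ge10$. Consider blocks of length $(N+19)\ell$ or $(N+19)\ell+1$ which carry the digit $b_*$ at position $0$, arbitrary digits from $\mathcal B$ at the positions $10\ell,11\ell,\ldots,(N+9)\ell$, and no others. Their concatenations, with each site labeled by its position in its block, form a mixing SFT $\Sigma$. Its entropy tends to $\log\Lambda$ as $L,N\to\infty$.

On $\Free(\Sigma)$ let $D$ be the set of points with a digit at the origin, and let $e$ be the central component of that digit on $D$, and $0$ elsewhere. Take $u,w$ from Proposition \ref{prop:control}. Let $v$ be the digit plus $u$ on $D$, and $0$ elsewhere. Then $z=Gv+w$ satisfies $\partial z=v\in\Z^d$, so $\varphi=z\bmod\Z^d$ is equivariant.

\emph{Injectivity.} Call a time $n$ \emph{calm} for $x$ if there is no digit in $[n-M,n+L+M]$; then $|z(T^nx)|\le\varepsilon$. If there is a digit at $t$, then $t-L-M-1$ and $t+M+1$ are calm and $v(T^tx)\ne0$. By ($*$), the orbit of $\varphi(x)$ leaves the $\varepsilon$-neighborhood of $0$ at some time between these two. Conversely, any time at which it is outside this neighborhood is at distance less than $\ell$ from a digit.

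Suppose that $\varphi(x)=\varphi(x')$. Then each digit of either point is at distance less than $2\ell$ from a digit of the other. Let a block of $x$ begin at $t$, and let $x'$ have a digit at $t'$ with $|t-t'|<2\ell$. If no block of $x'$ began at $t'$, then $x'$ would have a digit at $t'+5\ell$ or $t'-5\ell$. So $x$ would have one at a distance between $\ell$ and $9\ell$ from $t$, which is false. Thus a block of $x'$ begins at $t'$.

The times $t\pm5\ell$ are now calm for both points. Applying ($*$) to $z(T^nx)-z(T^nx')$ gives $A^{-t}v(T^tx)=A^{-t'}v(T^{t'}x')$, and $t=t'$ by \eqref{eq:sync}. Hence $x$ and $x'$ have the same block boundaries. Applying ($*$) in the same way around each remaining digit shows that the values of $v$ agree there, and these values determine the digits. So $x=x'$.
\end{proof}

\section{A finitary coding of irreducible automorphisms}\label{sec:finitary}

In this section we prove Theorem \ref{thm:finitary} for irreducible $A$. By (KS) we may assume $m\ge1$.

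\subsection{Choosing parameters}

Fix $0\ne b_0\in\Z^d$ and put $p=b_0^u$. Choose $0<\delta<1/4$ so that $16\delta<(1-\lambda)|b_0^s|$ and
\begin{equation}\label{eq:small}
b\in\Z^d,\quad|b^{cs}|\le4\delta,\quad|b^u|\le2|p|+1\quad\Longrightarrow\quad b=0 .
\end{equation}
There is $\Delta>0$ such that
\begin{equation}\label{eq:sep}
|A^np-p-b^u|\ge\Delta\qquad\text{if }n\ge0,\ b\in\Z^d,\ |b^{cs}|\le16\delta,\ (n,b)\ne(0,0).
\end{equation}
Indeed, the integer vectors $A^nb_0-b_0-b$ are nonzero, by the choice of $\delta$, and their $E^{cs}$-components are bounded. Their unstable components are therefore bounded away from $0$.

We fix further constants in the following order.
\begin{enumerate}
\item A small $\alpha>0$ and then a large integer $R$, both depending only on $m$; they are specified in Section \ref{sub:collapse}. Put $K=R^2$ and $\rho_i=\delta R^{-i}/(10mK)$ for $i\ge0$.
\item An integer $n_*$ with $\lambda^{n_*}R^\kappa\le1$ and $\Lambda^{n_*}\ge2R^m$.
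\item An integer $L\ge2n_*$ such that $2^dLK^m\le\Lambda^L/4$, and such that the $A^L$-image of a cube of a cubical grid in $E^u$ contains at least $\Lambda^L/2$ cubes of that grid. The latter holds for all large $L$, whatever the mesh. Then fix a grid $\mathcal G$ so fine that $\diam A^LI<\Delta/4$ for $I\in\mathcal G$.
\item An integer $L'$ such that for all $n\ge L'$, $I\in\mathcal G$ and $z\in E^{cs}$ there is $b\in\Z^d$ with $|z-b^{cs}|\le\rho_0$ and $p+b^u+B^u(1)\subseteq A^nI$. It exists by Lemma \ref{lem:lattice}.
\item An integer $\tau>L+L'$ with $\lambda^\tau\le1/10$.
\item A number $a>0$ such that $8a\|A\|^\tau$ is less than each of $1$, $\Delta$, $(1-\lambda)|p|$ and the side of the cubes of $\mathcal G$.
\end{enumerate}

\subsection{A plaque with nested returns}

A \emph{branch} of length $n\ge0$ is a pair $(n,b)$ with $b\in\Z^d$. We identify it with the map $\phi(u)=A^{-n}(u+b^u)$ of $E^u$. If $\phi=(n,b)$ and $\phi'=(n',b')$ with $n\le n'$, then $\phi^{-1}\phi'=(n'-n,\,b'-A^{n'-n}b)$. Let $B_j\subseteq E^u$ be the open ball of radius $ja$ about $p$. By \eqref{eq:sep} and the choice of $a$,
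\begin{equation}\label{eq:long}
(n,b)\ne(0,0),\quad|b^{cs}|\le16\delta,\quad\phi(B_3)\cap B_3\ne\emptyset\quad\Longrightarrow\quad n\ge\tau,
\end{equation}
and in that case $\diam\phi(B_3)<a$. The next lemma adapts the construction of nice sets in conformal dynamics \cite{RL}.

\begin{lem}\label{lem:nice}
There is an open set $Q$ with $B_1\subseteq Q\subseteq B_2$ such that every branch $\phi=(n,b)$ with $|b^{cs}|\le8\delta$ satisfies $\phi(Q)\subseteq Q$ or $\phi(Q)\cap Q=\emptyset$.
\end{lem}

\begin{proof}
In this proof we consider branches with $n\ge1$ and $|b^{cs}|\le8\delta$; the case $n=0$ is covered by \eqref{eq:long}. Call a finite family of branches a \emph{chain} if the union of the sets $\phi(B_2)$ is connected. We claim that this union lies in $\phi(B_3)$, where $\phi$ is a shortest member. Remove $\phi$ and split the rest into maximal chains. By induction on the number of members, each of them lies in some $\phi'(B_3)$ that meets $\phi(B_2)$. Applying \eqref{eq:long} to $\phi^{-1}\phi'$ gives $\phi'(B_3)\subseteq\phi(B_3)$, and the claim follows. By \eqref{eq:long} again, a chain that meets $B_1$ lies in $B_2$.

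Let $Q_0=B_1$, and let $Q_{k+1}$ be the union of $Q_k$ and all the sets $\phi(Q_k)$ that meet it. Inductively, every point of $Q_k\setminus B_1$ is covered by a chain that meets $B_1$, so $Q_k\subseteq B_2$. Take $Q=\bigcup_kQ_k$.
\end{proof}

We normalize Lebesgue measure on $E^u$ so that $Q$ has measure $1$. By \eqref{eq:small}, the set $Q+B^{cs}(2\delta)$ injects into $\T^d$, and we regard it as a subset of $\T^d$. Its subsets $z+Q$, with $z\in B^{cs}(2\delta)$, are called \emph{plaques}. Let $H=Q+B^{cs}(\delta)\subseteq\T^d$.

\begin{lem}\label{lem:tail}
There are $C,\beta,\ell>0$ such that the following holds for every $z\in E^{cs}$. For each $t\ge\ell$, some $u\in Q$ has $A^t(z+u)\in H$. For each $j$, the set of $u\in Q$ such that $A^t(z+u)\notin H$ for $0<t\le j$ has measure at most $Ce^{-\beta j}$.
\end{lem}

\begin{proof}
Take a grid in $E^u$ with cubes of diameter less than $a$. By Lemma \ref{lem:lattice} there is a radius such that, for any $z'\in E^{cs}$, every ball of that radius in $E^u$ contains a cube $I$ with $z'+I\subseteq H$ modulo $\Z^d$. The first statement follows.

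For large $k$, the image $A^kI$ of a cube is convex and has large inradius. So it meets $(1+o(1))\Lambda^k$ cubes, and for any $z'$ at least $c\Lambda^k$ of them have the property above, where $c>0$ does not depend on $k$. Fix a large $k$ and iterate. The points that miss $H$ at times $k,2k,\ldots,jk$ are covered by $O((1-c/2)^j\Lambda^{jk})$ sets of the form $A^{-jk}I$.
\end{proof}

\subsection{A renewal factor}

Let $W=B^c(2\delta)$. Partition $E^c$ into congruent half-open cubes of diameter $\rho_0$. Those that meet $W$ are called \emph{cells}, and we name a cell by its center $\omega$.

Fix $\omega$. A point $u\in Q$ \emph{returns} at time $n\ge1$ if $A^n(\omega+u)\in H$; time $0$ also counts as a return. A branch $\phi=(n,b)$ with $n\ge1$ is \emph{admissible} if
\[
|A^n\omega-b^{cs}|\le\delta\qquad\text{and}\qquad\phi(Q)\subseteq Q .
\]
Its \emph{domain} is $\phi(Q)$, which has measure $\Lambda^{-n}$. The first condition implies $|b^{cs}|\le4\delta$. So by Lemma \ref{lem:nice} and \eqref{eq:long}:
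\begin{itemize}
\item the set of points returning at time $n$ is the disjoint union of the admissible domains of length $n$;
\item any two admissible domains are nested or disjoint;
\item two returns of the same point are at least $\tau$ apart.
\end{itemize}

\begin{lem}\label{lem:code}
There are an integer $N$ and integers $c_n$, zero for $n<N$ and positive for $n\ge N$, such that $c_n\Lambda^{-n}$ decays exponentially and has sum $1$, and such that for each $\omega$ there is a set $\mathcal C_\omega$ of admissible branches with the following properties.
\begin{enumerate}
\item[(a)] The domains of its members are disjoint, and exactly $c_n$ of them have length $n$.
\item[(b)] If $u$ returns at time $n\geq1$, has no return in $(n-N,n)$, and is not in the domain of a member shorter than $n$, then $u$ is in the domain of a member of length $n$.
\end{enumerate}
\end{lem}

\begin{proof}
We shall choose a small $\gamma>0$ and then a large $N$. Define recursively
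\[
S_n=1-\sum_{i<n}c_i\Lambda^{-i},\qquad c_n=\lfloor\gamma S_n\Lambda^n\rfloor\quad(n\ge N).
\]
Then $S_{n+1}\ge(1-\gamma)S_n$. If $(1-\gamma)\Lambda>1$ and $\gamma\Lambda^N\ge2$, it follows that $\gamma S_n/2\le c_n\Lambda^{-n}\le\gamma S_n$ for $n\ge N$. This gives the assertions about $c_n$.

Suppose that the members shorter than $n$ have been chosen. Let $U_n\subseteq Q$ be the complement of their domains, a set of measure $S_n$. An admissible domain of length $i\le n$ that meets $U_i$ is contained in $U_i$. Call those of length $n$ \emph{available}, and call an available domain \emph{compulsory} if its points have no return in $(n-N,n)$. None is compulsory when $n<N$, because time $0$ is a return. For $n\ge N$ we must show that at most $c_n$ are compulsory and at least $c_n$ are available.

Assume $1-\gamma\ge e^{-\beta/2}$, and let $1\le j'\le j\le n$. Consider the points of $U_n$ with no return in $(n-j,n-j']$, and sort them by their last return $i\le n-j$. The points of $U_i$ that return at time $i$ form a union of full domains. Applying Lemma \ref{lem:tail} in each of these, we bound the measure of the set considered by
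\begin{equation}\label{eq:gap}
\sum_{i\le n-j}S_i\,Ce^{-\beta(n-j'-i)}\le C'e^{\beta j'-\beta j/2}S_n ,
\end{equation}
where $C'$ depends on neither $\gamma$ nor $N$. Taking $j=N$ and $j'=1$ shows that, for $N$ large in terms of $\gamma$, the compulsory domains have total measure at most $\gamma S_n/2$.

Next fix $j>\ell$ with $C'e^{\beta\ell-\beta j/2}\le1/2$, and require $N\ge j$. By \eqref{eq:gap}, at least half of $U_n$ has a return in $(n-j,n-\ell]$. Take the maximal admissible domains that meet $U_n$ and have length in this range. They are disjoint, lie in $U_{n-j}$, and have total measure at least $S_n/2$. By Lemma \ref{lem:tail}, each of them contains an admissible domain of length $n$. So the available domains have total measure at least
\[
\tfrac12\Lambda^{-j}S_n-(S_{n-j}-S_n)\ge\left(\tfrac12\Lambda^{-j}+1-(1-\gamma)^{-j}\right)S_n .
\]
This exceeds $\gamma S_n$ if $\gamma$ is small.
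\end{proof}

We use these sets to \emph{parse} forward orbits. Given a point $z+u$ on a plaque, let $\omega$ be the cell of $z^c$. For almost every $u$ there is a unique $\phi=(n,b)\in\mathcal C_\omega$ with $u\in\phi(Q)$, and we \emph{stop} at time $n$. At that time the orbit is at $z'+\phi^{-1}(u)$, where
\begin{equation}\label{eq:step}
z'=A^nz-b^{cs}.
\end{equation}
Since $n\ge\tau$, we have $|A^n(z-\omega)|\le\delta/5$, and so $|z'|\le2\delta$. Thus we are again on a plaque, and we continue. The same estimate shows that the orbit of $z+u$ lies on a plaque at every return of $u$.

Consider the open set
\[
H^*=\{z+u\,:\,u\in Q,\ |z^c|<\delta/2,\ |z^s|<\tfrac12\delta\|A^{-1}\|^{-N}\}.
\]

\begin{lem}\label{lem:forced}
A parse stops at every visit to $H^*$.
\end{lem}

\begin{proof}
Let the visit occur at time $n>0$, and let the last stop before it be at time $0$, at the point $z+u$. There is a branch $\phi=(n,b)$ with $u\in\phi(Q)$ and $|A^nz-b^{cs}|<\delta/2$. By \eqref{eq:long} we have $n\ge\tau$. Hence $|A^n\omega-b^{cs}|\le\delta$, and $n$ is a return.

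By Lemma \ref{lem:code}(b), it remains to see that $A^{-j}H^*$ meets no plaque for $0<j<N$. If $z'+u'\in H^*$ then $|A^{-j}z'|\le\delta/2$. So by \eqref{eq:small}, the point $A^{-j}(z'+u')$ can lie on a plaque only if $A^{-j}u'\in Q$. But $|A^{-j}u'|\le\lambda(|p|+2a)<|p|-2a$.
\end{proof}

Almost every orbit visits $H^*$ at arbitrarily early times, and by the lemma the parses begun at these visits agree. So almost every orbit has a canonical two-sided parse. Let $Z$ be the set of points with a stop at time $0$. Up to a null set, $Z$ is the union of the plaques reached by parses that begin in $H^*$. Hence, for normalized Haar measure on $Z$, the coordinate $u$ is uniform on $Q$ and independent of $z$. We call $w=z^c$ the \emph{state}, and denote its distribution by $\nu$. Since $H^*\subseteq Z\subseteq Q+B^{cs}(2\delta)$,
\begin{equation}\label{eq:density}
\text{$\nu$ has a density that is bounded, and is bounded below on $B^c(\delta/3)$.}
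\end{equation}

Let $\mathcal A$ be a set of \emph{symbols}, of which $c_n$ have length $n$, and give each symbol of length $n$ the probability $\Lambda^{-n}$. A \emph{labeling} assigns to every $w\in W$, measurably, a length-preserving bijection from $\mathcal A$ to $\mathcal C_\omega$, where $\omega$ is the cell of $w$. If the symbol $\sigma$ corresponds at $w$ to $(n,b)$, put $F_\sigma(w)=A^nw-b^c$. The states $w_t$ and symbols $\sigma_t$ at successive stops then satisfy
\[
w_{t+1}=F_{\sigma_t}(w_t).
\]
Each domain is mapped affinely onto a full plaque. Therefore, \emph{whatever the labeling}, $\sigma_0,\sigma_1,\ldots$ are independent, have the stated distribution, and are independent of $w_0$. Our task is to find a labeling for which the past symbols determine the state.

\subsection{Folding symbols}

For each \emph{level} $i\ge1$, Lemma \ref{lem:lattice} gives $g_1,\ldots,g_m\in\Z^d$ with
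\[
|g_l^{cs}-\rho_ie_l|\le\frac{\rho_i}{10m},\qquad|g_l^u|\le\Big(\frac{\rho_i}{10m}\Big)^{-\kappa},
\]
where $e_1,\ldots,e_m$ is an orthonormal basis of $E^c$. The vectors $g_l^c$ form a basis of $E^c$, and we call the corresponding coordinates \emph{level-$i$ coordinates}. A unit of length in these coordinates is between $\rho_i/2$ and $2\rho_i$. Let
\[
\Gamma_i=\Big\{\sum_lk_lg_l\,:\,k_l\in\Z,\ 0\le k_l<K\Big\},\qquad n_i=N_0+in_*,
\]
where $N_0\ge N$ is a large constant. By the choice of $n_*$ we have $\lambda^{n_i}|g^u|=O(\lambda^{N_0})$, uniformly in $i$ and $g\in\Gamma_i$.

\begin{lem}\label{lem:families}
If $N_0$ is large, there are $q>0$ and integers $M_i\ge1/\rho_i$ such that
\begin{equation}\label{eq:rates}
q2^{-i-1}\le q_i:=(KM_i)^m\Lambda^{-n_i}\le q2^{-i},
\end{equation}
and such that every $\mathcal C_\omega$ contains $M_i^m$ disjoint families of the form $\{(n_i,b+g):g\in\Gamma_i\}$ with $|A^{n_i}\omega-b^{cs}|\le\rho_0$.
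\end{lem}

\begin{proof}
Fix $\omega$ and $i$, and write $n=n_i$. We look for families consisting of first returns; these belong to $\mathcal C_\omega$ by Lemma \ref{lem:code}(b). Say that $u$ \emph{survives to time $t$} if none of the points $u+A^{-n}g^u$, $g\in\Gamma_i$, has a return in $(0,t]$. For given $t$ and $g$, a return at time $t$ requires $A^tu$ to lie in a \emph{hole}, namely a ball of radius $2a$ about a point $p+b^u-A^{t-n}g^u$ with $|b^{cs}|\le4\delta$. By \eqref{eq:sep}, the centers of these holes are $\Delta$-separated.

Fix $t_0$ with $\lambda^{t_0}\Delta<a$, and take $I_0\in\mathcal G$ containing $A^{t_0}p$. For large $N_0$ we have $|A^{t_0-n}g^u|<a/2$ for all $g\in\Gamma_i$. Then all the sets $A^{-t_0}I_0+A^{-n}g^u$ lie in $B_1$. Moreover $A^{-t_0}I_0$ survives to time $t_0$, by \eqref{eq:sep}, because up to that time its images stay within $\Delta/4$ of $A^tp$.

Suppose that $I\in\mathcal G$ and that $A^{-t}I$ survives to time $t$. During the next $L$ steps its image has diameter less than $\Delta/4$, so it meets at most one hole for each time and each $g$. At time $t+L$, each such hole meets at most $2^d$ cubes. Thus at least $\Lambda^L/2-2^dLK^m\ge\Lambda^L/4$ cubes $I'\subseteq A^LI$ are such that $A^{-t-L}I'$ survives to time $t+L$.

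Continue up to a time $t_1\in(n-L'-L,n-L']$. For each surviving cube $I$, the choice of $L'$ gives a branch $(n,b)$ with domain inside $A^{-t_1}I$ and with $|A^n\omega-b^{cs}|\le\rho_0$. Since $|g^{cs}|\le2mK\rho_i\le\delta/5$, all the branches $(n,b+g)$ are admissible. Their points have no return in $(0,t_1]$, and none in $(t_1,n)$ because $n-t_1<\tau$. So they are first returns.

Different cubes give different vectors $b$, and each set $b+\Gamma_i$ meets at most $(2K)^m$ of the others. As $L\ge2n_*$, we obtain at least
\[
X_i=c\,\Lambda^{n_i}2^{-n_i/n_*}
\]
disjoint families, with $c>0$ independent of $i$, $\omega$ and $N_0$. Put $M_i=\lfloor X_i^{1/m}\rfloor$. Since $\Lambda^{n_*}\ge2R^m$, for large $N_0$ we have $M_i\ge1/\rho_i$ and $M_i^m\ge X_i/2$ for all $i$. This gives \eqref{eq:rates}.
\end{proof}

We can now define the labeling. Among the symbols of length $n_i$, set aside $(KM_i)^m$ \emph{folding symbols of level $i$}, indexed by $\xi\in(M_i^{-1}\Z/K\Z)^m$. Their total probability is $q_i$. For each $\omega$, index the families of Lemma \ref{lem:families} by the classes $\xi\bmod\Z^m$. Given $\xi$ and a state $w$ in the cell $\omega$, let $b+\Gamma_i$ be the corresponding family, and put
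\[
y(w)=\begin{cases}A^{n_1}w-b^c&\text{if }i=1,\\ A^{n_i}w&\text{if }i\ge2.\end{cases}
\]
The symbol $\xi$ labels the branch $(n_i,b+g)$, where $g$ is the unique element of $\Gamma_i$ such that, in level-$i$ coordinates,
\[
y(w)-g^c\in\xi+[0,1)^m+K\Z^m .
\]
For fixed $w$, as $\xi$ runs through a class modulo $\Z^m$, the vector $g$ runs through $\Gamma_i$. The remaining symbols are called \emph{ordinary}. We match them with the remaining branches in any length-preserving way that depends only on $\omega$.

Let $X\subseteq W$ lie in one cell. An ordinary symbol maps $X$ isometrically. Say that a folding symbol \emph{cuts} $X$ if $y(X)$ meets more than one cube of the tiling $\xi+\Z^m+[0,1)^m$. Say that it \emph{tears} $X$ if $y(X)$ meets more than one cube of the tiling $\xi+K\Z^m+[0,K)^m$. With $C_0=5m$, the definition gives:
\begin{enumerate}
\item[(F1)] if $\sigma$ does not cut $X$, then $F_\sigma$ is an isometry on $X$;
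\item[(F2)] if $\sigma$ does not tear $X$, then $F_\sigma(X)$ lies in a translate of the level-$i$ unit cube, which has diameter at most $C_0\rho_i$;
\item[(F3)] in all cases, $F_\sigma$ increases distances in $X$ by at most $C_0K\rho_i$.
\end{enumerate}
At level $1$ we have $F_\sigma(w)=y(w)-g^c$, so (F2) holds even when $X$ meets several cells. This is the reason for treating that level differently.

\subsection{The central disc collapses}\label{sub:collapse}

\begin{prop}\label{prop:collapse}
For independent random symbols, $\diam F_{\sigma_{t-1}}\cdots F_{\sigma_0}(W)\to0$ almost surely.
\end{prop}

We first show that a small set tends to shrink as long as it stays away from the discontinuities. Then we exhibit a word that maps $W$ to a small set in a favorable position.

\subsubsection*{Contraction on average}

Call a pair $(x,\sigma)$ \emph{$\varepsilon$-bad} if $x$ is within $\varepsilon$ of the boundary of a cell, or if $\sigma$ is a folding symbol $\xi$ of some level $i$ and $y(x)$ is within $\varepsilon^{1/2}\rho_i$ of the boundary of the tiling $\xi+\Z^m+[0,1)^m$. Distances here are those of $E^c$. By \eqref{eq:density},
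\begin{equation}\label{eq:bad}
\nu\{x:(x,\sigma)\text{ is $\varepsilon$-bad}\}=O(\varepsilon^{1/2}),\quad\text{uniformly in }\sigma .
\end{equation}
We take $\alpha=1/(500C_0^2)$, and $R$ so large that $R^\alpha\ge2^7$ and that the conditions met below hold.

\begin{lem}\label{lem:drift}
There are $c,\varepsilon_*>0$ with the following property. Let $x\in X\subseteq W$, and let $r=\sup_{x'\in X}|x'-x|\le\varepsilon\le\varepsilon_*$. For a random symbol $\sigma$, let $r'=\sup_{x'\in X}|F_\sigma x'-F_\sigma x|$. Then
\[
\mathbb E\big[(r')^\alpha\,;\ (x,\sigma)\text{ is not $\varepsilon$-bad}\big]\le r^\alpha(1-cr^{\alpha/5}).
\]
\end{lem}

\begin{proof}
We may assume that $r>0$, and that $X$ lies in one cell, since otherwise every pair $(x,\sigma)$ is bad. Ordinary symbols give $r'=r$. So do folding symbols with $\rho_i^2>r$, unless the pair is bad, because for them $r<\varepsilon^{1/2}\rho_i$. If $\varepsilon_*$ is small, this covers level $1$.

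Consider a level $i$ with $\rho_i^2\le r$, and put $s=r/\rho_i\ge1/M_i$. The set $y(X)$ does not depend on $\xi$, and each of its coordinate projections lies in an interval of length $4s$. So, conditionally on the level, $X$ is cut with probability at most $C_0s$, and torn with probability at most $C_0s/K$. Let $\psi_i$ be the conditional expectation of $(r'/r)^\alpha-1$. By (F1)--(F3),
\[
\psi_i\le f(s)+f(s/K),\qquad\text{where }f(s)=\min(1,C_0s)\big((1+C_0/s)^\alpha-1\big).
\]
Since $(1+v)^\alpha-1\le2\alpha v^{1/2}$ for $v\geq0$, we have $f(s)\le2C_0^2\alpha\min(s^{1/2},s^{-1/2})$.

If $\varepsilon_*$ is small, one of these levels, say $j$, has $R^{1/2}\le s<R^{3/2}$. For this level
\[
\psi_j\le(C_0/s)^\alpha+(C_0s/K)(1+C_0K/s)^\alpha-1\le-\tfrac12,
\]
provided that $R$ is large. At level $j+k$ the value of $s$ is multiplied by $R^k$. As $K=R^2$ and $R\ge16$, this gives $\psi_{j+k}\le4C_0^2\alpha\min(1,4^{3/2-|k|})$. Also $q_{j+k}\le2^{|k|+1}q_j$ by \eqref{eq:rates}. Summing over the levels with $\rho_i^2\le r$,
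\[
\sum_iq_i\psi_i\le q_j\Big(-\frac12+4C_0^2\alpha\sum_{k\in\Z}2^{|k|+1}\min(1,4^{3/2-|k|})\Big)=q_j\Big(-\frac12+104C_0^2\alpha\Big)\le-\frac{q_j}4 .
\]
Finally, $q_j$ is comparable to $2^{-j}$, and $2^{-j}\ge R^{-j\alpha/5}$, which is comparable to $r^{\alpha/5}$.
\end{proof}

\subsubsection*{Safe points}

For $x\in W$ let $x_t=F_{\sigma_{t-1}}\cdots F_{\sigma_0}(x)$. Given an integer $P\ge1$, put $\varepsilon_t=(t+P)^{-4}$. Call $x$ \emph{$P$-safe} if, with probability at least $3/4$, there is no $t\ge0$ for which $(x_t,\sigma_t)$ is $\varepsilon_t$-bad. If $x$ has distribution $\nu$, then so does $x_t$, and $x_t$ is independent of $\sigma_t$. Hence \eqref{eq:bad} and Markov's inequality give
\begin{equation}\label{eq:safe}
\nu\{x:x\text{ is not $P$-safe}\}=O(1/P).
\end{equation}

\begin{lem}\label{lem:reset}
For every large $j$ there is a finite word of symbols which maps $W$ into a ball of radius $O(\rho_j)$ about a $4^j$-safe point.
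\end{lem}

\begin{proof}
We first claim that for every $i\ge1$ some word maps $W$ into a translate of the level-$i$ unit cube that lies in a single cell. Let $X=W$ if $i=1$, and otherwise let $X$ be the image obtained at step $i-1$. Fix a class of level-$i$ symbols modulo $\Z^m$. In level-$i$ coordinates $y(X)$ has diameter at most $8mR$; for $i=1$ this is because $y(W)\subseteq B^c(2\rho_0)$.

The representatives $\xi\in\R^m$ of the class for which $y(X)\subseteq\xi+[0,K)^m$ therefore form an array with at least $K-8mR-1\ge K/2$ entries in each direction. These symbols do not tear $X$, and the unit cubes that (F2) provides for them form a translate of the same array. Cells have side at least $R\rho_i/\sqrt m$. So for large $R$ one of these cubes lies in a single cell, which proves the claim.

Let $X$ be the image given by the claim for $i=j-1$, and let $w\in X$. Consider the $M_j^m$ families $b+\Gamma_j$ belonging to the cell of $X$. Any symbol for the family $b+\Gamma_j$ maps $X$ to within $O(\rho_j)$ of the point $x_b=A^{n_j}w-b^c\in B^c(2\rho_0)$.

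Suppose that no $x_b$ is within $\rho_j$ of a $4^j$-safe point. By Lemma \ref{lem:lattice}, $\Z^d$ has a measurable fundamental domain $\Omega\subseteq B^{cs}(\rho_j)+B^u(\rho_j^{-\kappa})$. The sets $b+\Omega$ are disjoint and have volume $1$. For $v$ in any of them, $v^s$ and $A^{-n_j}v^u$ are bounded independently of $j$, and $A^{n_j}w-v^c$ is a point of $B^c(\delta/3)$ that is not $4^j$-safe. Comparing volumes, and using \eqref{eq:density} and \eqref{eq:safe}, we find $M_j^m=O(\Lambda^{n_j}4^{-j})$. For large $j$ this contradicts \eqref{eq:rates}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:collapse}]
Let $j$ be large and $P=4^j$. Take the word and the safe point $x$ from Lemma \ref{lem:reset}, and let $X$ consist of $x$ together with the image of $W$ under this word. Apply independent random symbols to $X$, and let $r_t$ be the radius about $x_t$ of its image at time $t$.

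Say that the process is \emph{alive} at time $t$ if, for all $t'<t$, we have $r_{t'}\le\varepsilon_{t'}$ and $(x_{t'},\sigma_{t'})$ is not $\varepsilon_{t'}$-bad. Let $\mu_t=\mathbb E[r_t^\alpha\,;\text{ alive at }t]$. We have $r_t\le1$, and we may assume $c\le1$ in Lemma \ref{lem:drift}. That lemma and Jensen's inequality give
\[
\mu_{t+1}\le\mu_t-c\mu_t^{6/5}.
\]
Hence $\mu_t\le\min(r_0^\alpha,C''t^{-5})$, with $C''$ independent of $j$. By Markov's inequality, the probability that the process is ever alive with $r_t>\varepsilon_t$ is at most
\[
\sum_{t\ge0}(t+P)^{2}\min(r_0^\alpha,C''t^{-5})=O(P^3R^{-j\alpha}+P^{-2}).
\]
This tends to $0$ as $j\to\infty$, because $R^\alpha\ge2^7$. Since $x$ is safe, for large $j$ the process stays alive forever with probability at least $1/2$, and then $r_t\to0$.

The initial word has positive probability, so the event in the proposition has positive probability. If the event holds for $(\sigma_{t+1})_{t\ge0}$, then it holds for $(\sigma_t)_{t\ge0}$. By ergodicity of the shift it has probability $1$.
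\end{proof}

\subsection{Decoding}

Assign to almost every point of $\T^d$ the sequence that records, at each time, the current symbol of its parse and the time elapsed since the last stop. The image process is a countable-state Markov chain. It is mixing because $c_n>0$ for all $n\ge N$. Since $c_n\Lambda^{-n}$ decays exponentially, its stationary distribution has finite entropy and its return times have exponential tails. By (R), it remains to check that our map is a finitary isomorphism onto this chain.

The set $H^*$ and all domains are open. For each symbol, the branch that it labels is locally constant in $w$ outside finitely many hyperplanes, and almost surely no state lies on one of these. A finite portion of the output is determined by an earlier visit to $H^*$ and the finitely many branches that follow it. Hence the map is finitary.

Conversely, we have $w_0\in F_{\sigma_{-1}}\cdots F_{\sigma_{-t}}(W)$ for every $t$. These sets decrease with $t$, and their diameters have the same distributions as those in Proposition \ref{prop:collapse}. So the diameters tend to $0$ almost surely. Thus $w_0$, and likewise every $w_t$, is a continuous function of the symbols on a set of full measure. The same is then true of the branch used at each stop. The next $k$ branches determine the unstable coordinate at a stop up to $O(\lambda^k)$, and by \eqref{eq:step} the previous $k$ branches determine the stable coordinate up to $O(\lambda^k)$. So the map has a finitary inverse, and Theorem \ref{thm:finitary} holds for irreducible $A$. \qed

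\section{Proofs of Theorems \ref{thm:main}, \ref{thm:finitary} and \ref{thm:embedding}}

Let $Y$ be a torus with an ergodic automorphism. If the automorphism is reducible, let $Y''$ be a minimal nonzero invariant subtorus and let $Y'=Y/Y''$. Both carry ergodic automorphisms, the one on $Y''$ is irreducible, and $h(Y)=h(Y')+h(Y'')$. The quotient map splits as a homomorphism of tori, so $Y$ is a continuous skew product over $Y'$ with fiber $Y''$. By Corollary \ref{cor:split}, the part of $Y$ lying over $\Free(Y')$ is isomorphic to $\Free(Y')\times Y''$, by a Borel isomorphism that is finitary for Haar measure.

\begin{proof}[Proof of Theorem \ref{thm:finitary}]
A product of Bernoulli shifts is a Bernoulli shift. So the theorem follows from Section \ref{sec:finitary} and the splitting above, by induction on the dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
We first show, by induction on the dimension, that every free $X$ with $h(X)<h(Y)$ embeds in $Y$. In the irreducible case, combine (H) with Proposition \ref{prop:horseshoe}. Otherwise choose mixing SFTs with $h(\Sigma')<h(Y')$, $h(\Sigma'')<h(Y'')$ and $h(X)<h(\Sigma'\times\Sigma'')$; this is possible because entropies of mixing SFTs are dense in $(0,\infty)$. By (H), $X$ embeds in $\Sigma'\times\Sigma''$, and it maps to a free system $X'$ whose entropy is as small as we please. So $X$ embeds in $(\Sigma'\times X')\times(\Sigma''\times X')$. Both factors are free, so by induction this product embeds in $\Free(Y')\times Y''$, and hence in $Y$.

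In particular $Y$ contains every dark system. We use this through the following remark.
\begin{itemize}
\item[($**$)] If every dark system embeds in a Borel system $U$, then $U\sqcup D\cong U$ for every dark $D$.
\end{itemize}
Indeed, $D\times\N$, with the trivial action on $\N$, is dark. So $U$ contains a copy of it, and this copy absorbs one more copy of $D$.

Now let $X$ be as in the theorem, and let $0=h_0<h_1<\cdots$ tend to $h(Y)$. Using the Borel ergodic decomposition, partition $X$ into invariant Borel sets $X_n$ whose ergodic measures have entropy in $[h_n,h_{n+1})$. Each $X_n$ has an embedding $\pi_n$ into $Y$. The set of $x\in X_n$ such that $\pi_n(x)\in\pi_k(X_k)$ for some $k<n$ is dark, because the entropy ranges are disjoint. Let $D$ be the union of these sets. Then $X\setminus D$ embeds in $Y$, so $X$ embeds in $Y\sqcup D\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
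Let $h$ be the common entropy. By (B), or by Parry's theorem in the case of an SFT, $Y_i$ has a unique measure of maximal entropy $\mu_i$. By Theorem \ref{thm:finitary} and (KS), there is an equivariant homeomorphism between invariant Borel sets $Y_i^0\subseteq\Free(Y_i)$ of full $\mu_i$-measure.

By Theorem \ref{thm:embedding} or (H), each $Y_i$ contains a copy of $\Free(\Sigma)$, where $\Sigma$ is a mixing SFT with $0<h(\Sigma)<h$. This copy is $\mu_i$-null. Shrinking the two sets $Y_i^0$ simultaneously, we may assume that $Y_i^0$ misses this copy and consists of $\mu_i$-generic points.

Let $U_i=\Free(Y_i)\setminus Y_i^0$. By (H) it contains every dark system, and all its ergodic measures have entropy less than $h$. So $U_1$ embeds in $Y_2$. The part of $U_1$ that lands in $Y_2^0$ is dark, and therefore ($**$) shows that $U_1$ embeds in $U_2$. By symmetry $U_2$ embeds in $U_1$. The Cantor--Bernstein construction now gives a Borel isomorphism $U_1\to U_2$, which we combine with the homeomorphism $Y_1^0\to Y_2^0$.
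\end{proof}

\section{Proof of Proposition \ref{prop:example}}

Let $\Z_2$ be the $2$-adic integers, with valuation $v$, and let $s(n)$ be the sum of the binary digits of $n\ge0$. Note that $s(n+1)-s(n)=1-v(n+1)$. The map
\[
T(x,a)=(x+1,\ a+1-v(x+1))
\]
is a homeomorphism of $(\Z_2\setminus\Z)\times\Z/3\Z$. Let $X=X_0\times\Z/3\Z$, where $X_0\subseteq\Z_2\setminus\Z$ is a comeager, Haar-null Borel set invariant under $x\mapsto x+1$. The odometer is uniquely ergodic, so $X$ is dark.

An equivariant Borel map $X\to Y_\infty$ is given by Borel functions $\varphi_j:X\to\F_2$ with $\varphi_j=\varphi_{j+1}\circ T+\varphi_{j+1}$. In characteristic $2$ this implies
\begin{equation}\label{eq:frob}
\varphi_j=\varphi_{j+2^k}\circ T^{2^k}+\varphi_{j+2^k}.
\end{equation}
We claim that, for each $j$ and a comeager set of $x$, the value $\varphi_j(x,a)$ does not depend on $a$. This shows that the map is not injective.

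Put $a_k(x,a)=a-s(x\bmod2^k)$. By the Baire property, every cylinder of $\Z_2$ contains a cylinder $r+2^k\Z_2$, with $0\le r<2^k$, over which $\varphi_j=g(a_k)$ off a meager set, for some $g:\Z/3\Z\to\F_2$. It suffices to show that $g$ is constant.

In the same way, over some smaller cylinder $r'+2^l\Z_2$ the function $\varphi_{j+2^k}$ depends only on $a_l$, off a meager set. The map $T^{2^l}$ takes $r'+2^lx'$ to $r'+2^l(x'+1)$, and it changes $a_l$ by $1-v(x'+1)$. Choose a generic $x'$ with $v(x'+1)=1$. Then $a_l$ keeps one value $\theta$, which we may prescribe, during these $2^l$ steps. Summing \eqref{eq:frob} over the corresponding $2^{l-k}$ steps of $T^{2^k}$ gives
\[
\sum_{0\le i<2^{l-k}}g(\theta+s(i))=0\qquad\text{for all }\theta\in\Z/3\Z .
\]
In other words $(1+U)^{l-k}g=0$, where $Ug(\theta)=g(\theta+1)$. Since $(1+U)^4=1+U^4=1+U$, it follows that $(1+U)g=0$. Thus $g$ is constant, and $X$ does not embed in $Y_\infty$. By (H) it does embed in the full $2$-shift, which gives the second assertion. \qed

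\begin{thebibliography}{99}

\bibitem{Berg} K.~Berg, Convolution of invariant measures, maximal entropy, \emph{Math. Systems Theory} 3 (1969).

\bibitem{Boyle} M.~Boyle, The work of Mike Hochman on multidimensional symbolic dynamics and Borel dynamics, arXiv:1810.10622.

\bibitem{BBG} M.~Boyle, J.~Buzzi and R.~G\'omez, Almost isomorphism for countable state Markov shifts, \emph{J. Reine Angew. Math.} 592 (2006).

\bibitem{Bur} D.~Burguet, Topological and almost Borel universality for systems with the weak specification property, \emph{Ergodic Theory Dynam. Systems} 40 (2020).

\bibitem{CM} N.~Chandgotia and T.~Meyerovitch, Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond, \emph{Proc. London Math. Soc.} 123 (2021).

\bibitem{CU} N.~Chandgotia and S.~Unger, Borel factors and embeddings of systems in subshifts, arXiv:2203.09359.

\bibitem{GS} V.~S.~Grinberg and S.~V.~Sevast'yanov, Value of the Steinitz constant, \emph{Funct. Anal. Appl.} 14 (1980).

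\bibitem{Hoch} M.~Hochman, Every Borel automorphism without finite invariant measures admits a two-set generator, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{Katz} Y.~Katznelson, Ergodic automorphisms of $T^n$ are Bernoulli shifts, \emph{Israel J. Math.} 10 (1971).

\bibitem{KS1} M.~Keane and M.~Smorodinsky, Bernoulli schemes of the same entropy are finitarily isomorphic, \emph{Ann. of Math.} 109 (1979).

\bibitem{KS2} M.~Keane and M.~Smorodinsky, Finitary isomorphisms of irreducible Markov shifts, \emph{Israel J. Math.} 34 (1979).

\bibitem{Led} F.~Ledrappier, Un champ markovien peut \^etre d'entropie nulle et m\'elangeant, \emph{C. R. Acad. Sci. Paris} 287 (1978).

\bibitem{LindS} D.~Lind, The structure of skew products with ergodic group automorphisms, \emph{Israel J. Math.} 28 (1977).

\bibitem{LindF} D.~Lind, Finitarily splitting skew products, in \emph{Ergodic Theory and Dynamical Systems I}, Birkh\"auser, 1981.

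\bibitem{LindQ} D.~Lind, Dynamical properties of quasihyperbolic toral automorphisms, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem{LindR} D.~Lind, Ergodic group automorphisms are exponentially recurrent, \emph{Israel J. Math.} 41 (1982).

\bibitem{LS} E.~Lindenstrauss and K.~Schmidt, Symbolic representations of nonexpansive group automorphisms, \emph{Israel J. Math.} 149 (2005).

\bibitem{Mar} B.~Marcus, A note on periodic points for ergodic toral automorphisms, \emph{Monatsh. Math.} 89 (1980).

\bibitem{QS} A.~Quas and T.~Soo, Ergodic universality of some topological dynamical systems, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{RL} J.~Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem{Rud} D.~Rudolph, A mixing Markov chain with exponentially decaying return times is finitarily Bernoulli, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

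\bibitem{Salo} V.~Salo, Conjugacy of transitive SFTs minus periodic points, preprint (2021).

\bibitem{Slu} K.~Slutsky, Regular cross sections of Borel flows, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{Young} L.-S.~Young, Statistical properties of dynamical systems with some hyperbolicity, \emph{Ann. of Math.} 147 (1998).

\end{thebibliography}

\end{document}
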